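\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\nc}{\newcommand}
\nc{\BC}{\mathbb{C}} \nc{\BR}{\mathbb{R}} \nc{\BQ}{\mathbb{Q}} \nc{\BZ}{\mathbb{Z}}
\nc{\CO}{\mathcal{O}} \nc{\CP}{\mathcal{P}} \nc{\CQ}{\mathcal{Q}} \nc{\CF}{\mathcal{F}}
\nc{\fc}{\mathfrak{c}} \nc{\fh}{\mathfrak{h}} \nc{\fL}{\mathfrak{L}} \nc{\fS}{\mathfrak{S}}
\nc{\sR}{\mathsf{R}} \nc{\sM}{\mathsf{M}} \nc{\sH}{\mathsf{H}}
\nc{\bG}{\mathbf{G}} \nc{\bK}{\mathbf{K}}
\nc{\tU}{\widetilde{U}} \nc{\ol}{\overline}
\DeclareMathOperator{\End}{End} \DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext} \DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aut}{Aut} \DeclareMathOperator{\Ind}{Ind}
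\DeclareMathOperator{\Irr}{Irr} \DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec} \DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\tr}{tr} \DeclareMathOperator{\Coh}{Coh}

\title[Procesi bundles and stable constellations]{Procesi bundles, stable constellations and the wreath $n!$ conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bezrukavnikov and Finkelberg derived wreath Macdonald positivity from a triangularity theorem for two quotients of the fibers of the Procesi bundle. We determine the fibers themselves. For any finite group $G\subset Sp(V)$ and any Procesi bundle on a projective symplectic resolution $Y$ of $V/G$, the fibers are exactly the $G$-constellations that are stable for an explicit parameter, and $Y$ is their fine moduli space. For wreath products this is the extension of the $n!$ theorem conjectured by Haiman.

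The triangularity theorem follows, with the bound on the support replaced by a determination of its cycle. The method is hyperk\"ahler rotation. It also realizes every projective crepant partial resolution of any $V/G$ as the normalized main component of a moduli space of constellations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Haiman's proof \cite{H1} of Macdonald positivity produces a vector bundle of rank $n!$ on the Hilbert scheme of $n$ points in the plane, the \emph{Procesi bundle}. It induces a derived McKay equivalence, and each of its fibers is generated over $\BC[x_1,\dots,x_n,y_1,\dots,y_n]$ by an $\fS_n$-invariant vector. The latter property is the $n!$ theorem. In \cite[\S 7.2]{H2} Haiman proposed extending this picture to the wreath products $\Gamma_n=\fS_n\ltimes\Gamma^n$, where $\Gamma\subset SL_2(\BC)$ is finite, with Nakajima quiver varieties in place of the Hilbert scheme.

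A bundle $\CP$ giving the derived equivalence was constructed by Bezrukavnikov and Kaledin \cite{BK}. For cyclic $\Gamma$, Bezrukavnikov and Finkelberg \cite[Theorem 1.1]{BF} proved that the torus fixed points in the support of the $\lambda$-isotypic part of $\CP/\sum x_i\CP$ are $\lambda$ and some points below $\lambda$ in a dominance order, with a similar statement for the $y_i$. This gives wreath Macdonald positivity. A footnote to their introduction records that their method does not reach the $n!$ theorem.

For wreath products the fibers are not cyclic in general (see \cite{OS}). Haiman's substitute \cite[Conjecture 7.2.13]{H2} is that the quiver variety is a component of a moduli space of \emph{stable constellations}, and that the $\Gamma_{n-1}$-invariants of the universal family form its tautological bundle. Losev \cite{L1} classified the Procesi bundles on these varieties and found one with the required invariants. What remains is stability.

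We prove stability for all Procesi bundles and all finite symplectic groups, and we show that the resolution is the whole moduli scheme. A sharper form of the theorem of \cite{BF} is then deduced.

As far as we know, a description by stable constellations was available only in the following cases: surfaces (\cite{Kr}, \cite{KV}), symmetric groups \cite{H1}, the Hilbert scheme of the minimal resolution of $\BC^2/\Gamma$ (Gordon and Smith \cite{GS}, using Haiman's theorem), and the binary tetrahedral group in $Sp_4$ (in a version of Yamagishi's preprint \cite{Y}). For subgroups of $SL_3$ the analogous statement about resolutions is the Craw--Ishii conjecture \cite{CI}, proved in \cite{Y}.

The closest work in method is Griffeth's recent proof of the $n!$ theorem \cite{Gr}. He rotates the graded simple modules over the rational Cherednik algebra of $\fS_n$ into modules over the polynomial ring by means of a trace identity. Our Lemma~\ref{key} extends his identity to all groups and all parameters, and we linearize it to control the moduli scheme. The rotation goes back to Kronheimer \cite{Kr} for surfaces, and Gordon \cite{G2} applied it to the quiver varieties of cyclic wreath products. The identity is a finite dimensional counterpart of Verbitsky's theorem on hyperholomorphic bundles \cite{V}.

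\subsection{}\label{results}
We now state the results. The ground field is $\BC$. Let $(V,\omega)$ be a symplectic vector space of dimension $2n$, identified with its dual. Let $G\subset Sp(V)$ be finite, and put $A=\BC[V]\rtimes G$. A \emph{constellation} is an $A$-module which is isomorphic to $\BC G$ as a $G$-module.

Let $S\subset G$ be the set of symplectic reflections, that is, of $s$ with $\operatorname{rk}(1-s)=2$. Let $\fc$ be the space of conjugation invariant functions $S\to\BC$. For $\xi\in\fc$ and a finite dimensional $G$-module $N$ put
$$z_\xi=\sum_{s\in S}\xi_s s,\qquad \theta_\xi(N)=\tr(z_\xi|N).$$
We call $\xi$ \emph{real} (\emph{rational}) if all values of $\theta_\xi$ are real (rational). Thus $\xi$ is real iff $\xi_{s^{-1}}=\ol{\xi_s}$ for all $s$. Note that $\theta_\xi(\BC G)=0$.

A constellation is \emph{$\xi$-semistable} (\emph{$\xi$-stable}) if $\theta_\xi(N)\ge0$ (respectively, $>0$) for every proper nonzero submodule $N$. For rational $\xi$ we denote by $M_\xi$ King's moduli scheme of $\xi$-semistable constellations, and by $M^s_\xi$ its stable locus.

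A family of constellations $\CQ$ on a variety decomposes as $\bigoplus_{\rho\in\Irr G}\rho\otimes\CQ_\rho$. For an additive function $\theta$ on $G$-modules we put
$$L_\theta(\CQ)=\sum_\rho\theta(\rho)\,[\det\CQ_\rho]\in\Pic\otimes\BR,\qquad L_\xi=L_{\theta_\xi}.$$

Let $\pi:Y\to V/G$ be a projective symplectic resolution. A \emph{Procesi bundle} is a vector bundle $\CP$ on $Y$ with an isomorphism of $\BC[V]^G$-algebras $A\cong\End\CP$, such that $\Ext^{>0}(\CP,\CP)=0$ and
$$\Phi=R\Gamma(\CP\otimes-):\ D^b(\Coh Y)\to D^b(A\text{-mod})$$
is an equivalence. Its fibers are constellations, since this is so over the free orbits. We twist $\CP$ by a line bundle so that $\CP^G=\CO_Y$. The bundles of \cite{BK,BF,L1} are of this kind. Put
$$\fc(\CP)=\{\xi\in\fc\text{ real}:\ L_\xi(\CP)\text{ is ample}\}.$$

\begin{thm}\label{main}
Let $\CP$ be a Procesi bundle on a projective symplectic resolution $Y$ of $V/G$. Then $\fc(\CP)$ is a nonempty open cone, in which the rational points are dense. For every rational $\xi\in\fc(\CP)$, all $\xi$-semistable constellations are stable, and $\CP$ is the universal family for an isomorphism of schemes $Y\cong M_\xi$. In particular, the fibers of $\CP$ are exactly the $\xi$-stable constellations, each occurring once.
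\end{thm}

The proof is in subsection~\ref{proofmain}. By \cite[Theorem 1.2]{L1}, each quiver variety resolving $\BC^{2n}/\Gamma_n$ carries a Procesi bundle whose $\Gamma_{n-1}$-invariants form the tautological bundle. Hence:

\begin{cor}
Haiman's conjecture recalled above holds for all finite $\Gamma\subset SL_2(\BC)$ and all $n$.
\end{cor}

Now suppose that $V=\fh^*\oplus\fh$ and $G\subset GL(\fh)$, as in \cite{BF}, and let $x_i\in\fh^*$, $y_i\in\fh$ be dual bases. The torus $T=\BC^\times$ acts on $Y=M_\xi$ by rescaling the operators $x_i$ by $t$ and $y_i$ by $t^{-1}$. The fiber of $\CP$ at a fixed point is graded, with $\deg x_i=1$ and $\deg y_i=-1$. For a fixed point $p$ let $\fL_p$ be the closure of the cell $\{p':\lim_{t\to\infty}tp'=p\}$. The \emph{geometric order} on $Y^T$ is generated by the relations $p'\preceq p$ for $p'\in\fL_p$.

\begin{thm}\label{support}
Let $Y$ and $\CP$ be as in Theorem~\ref{main}, with $G\subset GL(\fh)$.

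a) There is a bijection $\rho\mapsto p_\rho$ from $\Irr G$ to $Y^T$ such that $\rho$ is the lowest degree component of the fiber $\CP_{p_\rho}$.

b) The sheaf $\CF_\rho=\Hom_G(\rho,\CP/\sum x_i\CP)$ is Cohen--Macaulay of dimension $n$. Its cycle is the unique cycle of the form
$$[\fL_{p_\rho}]+\sum_{p\prec p_\rho}m_p[\fL_p]$$
whose $T$-equivariant cohomology class restricts to zero at all fixed points other than $p_\rho$.
\end{thm}

In particular, the support of $\CF_\rho$ is the union of $\fL_{p_\rho}$ and the $\fL_p$ with $m_p\neq0$, and its fixed points are $\preceq p_\rho$. For cyclic wreath products a relation in the geometric order implies the same relation in the dominance order \cite[Proposition 7.10]{G2}. So, up to labelling conventions, Theorem~\ref{support} and its counterpart for the $y_i$ contain \cite[Theorem 1.1]{BF} over $\BC$.

The bound by the geometric order also comes out of Losev's proof of wreath positivity \cite{L2}. The cycle in (b) is the stable envelope of Maulik and Okounkov \cite[\S3]{MO}, whose relation to Verma modules is familiar to experts. We do not give a combinatorial rule for the numbers $m_p$. Theorem~\ref{support} is proved in section~\ref{secsupp}, where we also recover the $n!$ theorem.

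Most quotients $V/G$ have no symplectic resolution, and for them we have the following. A \emph{crepant partial resolution} will mean a normal variety with a projective crepant birational morphism to $V/G$. Let $X_\xi$ be the Calogero--Moser space recalled in subsection~\ref{sra}.

\begin{thm}\label{all}
Let $G\subset Sp(V)$ be any finite group.

a) For rational $\xi$ the scheme $M^s_\xi$ is smooth, irreducible and symplectic, of dimension $2n$. The normalization $Y_\xi$ of its closure in $M_\xi$ is a crepant partial resolution of $V/G$, and it is homeomorphic to $X_\xi$. The variety $X_\xi$ is smooth iff $M_\xi^s$ is closed in $M_\xi$, and then $M_\xi=M^s_\xi=Y_\xi$.

b) Every crepant partial resolution of $V/G$ is isomorphic over $V/G$ to some $Y_\xi$.
\end{thm}

\section{Rotation of modules}

\subsection{Notations}
Since $G$ is finite, there is an antilinear map $J:V\to V$ commuting with $G$ such that $J^2=-1$ and $\omega(u,Jv)$ is a positive definite Hermitian form. Fix an orthonormal basis $e_1,\dots,e_{2n}$ with $e_{n+i}=Je_i$ for $i\le n$. The tensor $\sum_{i=1}^{2n}e_i\otimes Je_i$ is skew-symmetric and independent of the basis. For $s\in S$ let $u_s$ be the orthogonal projection of $u$ to the image of $1-s$, and put $\omega_s(u,v)=\omega(u_s,v_s)$.

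Let $E=\BC G$ with its standard metric, and give $\End E$ the metric $\tr(BB'^*)$. Put
$$\sR=\Hom_G(V,\End E),\qquad\bG=\Aut_G(E),$$
and let $\bK\subset\bG$ be the unitary subgroup. For $a\in\sR$ write $a_i=a(e_i)$ and
$$a^\dagger(v)=-a(Jv)^*.$$
The map $a\mapsto a^\dagger$ is an antilinear map from $\sR$ to itself, and $a^{\dagger\dagger}=-a$.

By a \emph{form} we mean an alternating bilinear map $\alpha:V\times V\to\End E$. We put
$$\|\alpha\|^2=\sum_{i<j}\|\alpha(e_i,e_j)\|^2,\qquad\Lambda\alpha=\frac12\sum_{i=1}^{2n}\alpha(e_i,Je_i).$$
The same notation for scalar forms gives $\|\omega_s\|=\Lambda\omega_s=1$. For $a,b\in\sR$ and $c\in\fc$ define forms
\begin{gather*}
[a\wedge b](u,v)=[a(u),b(v)]+[b(u),a(v)],\\
F(a)=\tfrac12[a\wedge a],\qquad D(a)=[a\wedge a^\dagger],\qquad\kappa_c=\sum_{s\in S}c_s\,\omega_s\,s.
\end{gather*}
The bracket is symmetric in $a$ and $b$. Directly from the definitions,
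\begin{equation}\label{basic}
[a^\dagger\wedge b^\dagger](Ju,Jv)=-[a\wedge b](u,v)^*,\qquad
\Lambda[a\wedge b^\dagger]=\sum_i[a_i,b_i^*],\qquad\Lambda\kappa_c=z_c .
\end{equation}
For real $c$ we also have $\kappa_c(Ju,Jv)=\kappa_c(u,v)^*$. Finally,
$$\mu(a)=\Lambda D(a)=\sum_i[a_i,a_i^*]$$
is the moment map for the action of $\bK$ on $\sR$.

\subsection{The trace identity}
The next lemma says that, once the commutation relations hold, the form $D(a)$ is determined by its contraction $\mu(a)$. For $G=\fS_n$, $\xi=0$ and $F(a)=\kappa_c$ it is due to Griffeth \cite{Gr}.

\begin{lem}\label{key}
For all $a\in\sR$ and $c,\xi\in\fc$ we have
$$\|D(a)-\kappa_\xi\|^2\le\|\mu(a)-z_\xi\|^2+2\|F(a)-\kappa_c\|^2 .$$
\end{lem}

\begin{proof}
Consider the indefinite Hermitian form $q(\alpha)=\|\alpha\|^2-\|\Lambda\alpha\|^2$ and the symmetric bilinear form
$$B(\alpha,\beta)=\tr(\Lambda\alpha\,\Lambda\beta)-\sum_{i<j}\tr\big(\alpha(e_i,e_j)\,\beta(Je_i,Je_j)\big).$$
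Let $b\in\sR$ and $\alpha=F(b)$, so that $\alpha(u,v)=[b(u),b(v)]$. Invariance of the trace and the Jacobi identity give
$$\tr\big(\alpha(v_1,v_2)\alpha(v_3,v_4)-\alpha(v_1,v_3)\alpha(v_2,v_4)+\alpha(v_1,v_4)\alpha(v_2,v_3)\big)=0.$$
Substitute $(e_i,Je_i,e_j,Je_j)$ and sum over all $i,j$. The first term contributes $4\tr((\Lambda\alpha)^2)$. By skew-symmetry of $\sum e_j\otimes Je_j$, each of the other two contributes $-2\sum_{i<j}\tr(\alpha(e_i,e_j)\alpha(Je_i,Je_j))$. Thus $B(F(b),F(b))=0$.

Take $b=a+\zeta a^\dagger$, so that $F(b)=F(a)+\zeta D(a)+\zeta^2F(a^\dagger)$. The coefficient of $\zeta^2$ gives
$$B(D(a),D(a))+2B(F(a),F(a^\dagger))=0.$$
By \eqref{basic} we have $D(a)(Ju,Jv)=D(a)(u,v)^*$ and $F(a^\dagger)(Ju,Jv)=-F(a)(u,v)^*$. In particular, $\Lambda D(a)$ is self-adjoint and $\Lambda F(a^\dagger)=-(\Lambda F(a))^*$. So the identity reads
\begin{equation}\label{qq}
q(D(a))=2q(F(a)).
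\end{equation}

Now let $\alpha=[a\wedge b]$ for some $b\in\sR$, and let $s\in S$. If $u\in V^s$, then $a(u)$ and $b(u)$ commute with $s$, whence $\tr(\alpha(u,v)s^{-1})=0$. Therefore the scalar form $\tr(\alpha s^{-1})$ is a multiple of $\omega_s$. Applying $\Lambda$, we see that the coefficient is $\tr(\Lambda\alpha\cdot s^{-1})$. Hence
$$\langle\alpha,\omega_ss\rangle=\langle\Lambda\alpha,s\rangle=\langle\Lambda\alpha,\Lambda(\omega_ss)\rangle .$$
This shows that $F(a)$ and $D(a)$ are $q$-orthogonal to every $\kappa_c$.

Since $E$ is the regular representation, distinct elements of $S$ are orthogonal in $\End E$. Hence $\|\kappa_c\|=\|z_c\|$, that is, $q(\kappa_c)=0$. Now \eqref{qq} gives
$$q(D(a)-\kappa_\xi)=2q(F(a)-\kappa_c)\le2\|F(a)-\kappa_c\|^2,$$
which is the assertion.
\end{proof}

For real $\xi$ put $\sM(\xi,c)=\{a\in\sR:\ F(a)=\kappa_c,\ \mu(a)=z_\xi\}$.

\begin{cor}\label{rot}
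a) For $a\in\sM(\xi,c)$ we have $D(a)=\kappa_\xi$.

b) The map $a\mapsto a+a^\dagger$ is a $\bK$-equivariant homeomorphism $\sM(\xi,0)\to\sM(0,\xi)$.
\end{cor}

\begin{proof}
Part (a) is immediate from the lemma. For (b), note that if $F(a)=\kappa_c$ with $c$ real, then $F(a^\dagger)=-\kappa_c$. The real linear automorphism $a\mapsto a'=a+a^\dagger$ of $\sR$ has inverse $a=(a'-a'^\dagger)/2$, and
\begin{align*}
F(a')&=F(a)+D(a)+F(a^\dagger),& D(a')&=2F(a^\dagger)-2F(a),\\
4F(a)&=F(a')-D(a')+F(a'^\dagger),& 2D(a)&=F(a')-F(a'^\dagger).
\end{align*}
Together with (a), these formulas show that $(F(a),D(a))=(0,\kappa_\xi)$ iff $(F(a'),D(a'))=(\kappa_\xi,0)$, and that these conditions define the two sets.
\end{proof}

\subsection{Linearization}
For $a\in\sM(\xi,c)$ put
$$\sH(a)=\{b\in\sR:\ [a\wedge b]=0,\ \Lambda[b\wedge a^\dagger]=0\}.$$
The first equation is the linearization of $F(a)=\kappa_c$. By \eqref{basic}, the second says that $b$ is orthogonal to the $\bG$-orbit of $a$.

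\begin{lem}\label{harm}
We have $\sH(a)=\{b\in\sR:\ [a\wedge b]=[a^\dagger\wedge b]=0\}$. Consequently $\sH(a)$ is stable under $\dagger$, and $\sH(a)=\sH(a+a^\dagger)$ for $a\in\sM(\xi,0)$.
\end{lem}

\begin{proof}
Let $b\in\sH(a)$ and $t\in\BC$. Then
\begin{align*}
F(a+tb)-\kappa_c&=t^2F(b),\\
D(a+tb)-\kappa_\xi&=t[b\wedge a^\dagger]+\bar t[a\wedge b^\dagger]+|t|^2D(b).
\end{align*}
We have $\Lambda[a\wedge b^\dagger]=(\Lambda[b\wedge a^\dagger])^*=0$. So the right hand side of Lemma~\ref{key} at the point $a+tb$ is $O(|t|^4)$. It follows that $t[b\wedge a^\dagger]+\bar t[a\wedge b^\dagger]=0$ for all $t$, whence $[b\wedge a^\dagger]=0$. This proves the first claim.

Stability under $\dagger$ now follows from \eqref{basic}. The last claim holds because $a+a^\dagger$ and $(a+a^\dagger)^\dagger=a^\dagger-a$ span the same space as $a$ and $a^\dagger$.
\end{proof}

\section{Moduli of constellations and Calogero--Moser spaces}

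This section proves Theorem~\ref{all}(a).

\subsection{Symplectic reflection algebras}\label{sra}
Let $H_c$ be the quotient of the smash product of the tensor algebra of $V$ with $G$ by the relations $uv-vu=\kappa_c(u,v)$. Thus $H_0=A$, and the $H_c$-module structures on $E$ extending the $G$-action are the solutions of $F(a)=\kappa_c$. Let $Z_c$ be the center of $H_c$, and put $X_c=\Spec Z_c$.

We use the following facts from \cite[\S\S1,3]{EG} and \cite[\S7]{BG}.\footnote{They are often stated for indecomposable $V$. That hypothesis enters only in the commutativity of the spherical subalgebra, which reduces to the subgroup generated by $S$, a product of indecomposable groups.}
\begin{enumerate}
\item[(i)] We have $\operatorname{gr}H_c=A$. The algebra $H_c$ is finite over $Z_c$, and $X_c$ is an irreducible normal variety of dimension $2n$.
\item[(ii)] A simple $H_c$-module has dimension $|G|$ iff it lies over the smooth locus $X_c^{sm}$. Over $X_c^{sm}$ the algebra $H_c$ is the endomorphism algebra of a vector bundle whose fibers are isomorphic to $\BC G$.
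\end{enumerate}
In particular, $\dim\Ext^1_{H_c}(E',E')=2n$ for every simple module $E'$ of dimension $|G|$.

For rational $\xi$ let $M_{\xi,c}$ be the GIT quotient of the scheme $\{F(a)=\kappa_c\}$ by $\bG$ with respect to $\theta_\xi$, so that $M_\xi=M_{\xi,0}$. We recall its properties from \cite{Ki}. It is projective over the affine scheme $M_{0,c}$, which parametrizes semisimple modules. The trivial representation occurs in $E$ once, so the stable locus $M^s_{\xi,c}$ is a fine moduli space. Its tangent spaces are the groups $\Ext^1$. A family $\CQ$ of semistable modules defines a morphism to $M_{\xi,c}$, under which the polarization pulls back to a positive multiple of $L_\xi(\CQ)$.

By the Kempf--Ness theorem (\cite[\S6]{Ki}, \cite[\S4]{Ho}) the natural map
\begin{equation}\label{KN}
\sM(\xi,c)/\bK\to M_{\xi,c}
\end{equation}
is a homeomorphism in the classical topology. A point $a\in\sM(\xi,c)$ is stable iff no proper nonzero $G$-submodule of $E$ is preserved by all the operators $a(v)$ and $a(v)^*$. In that case the tangent space is $\sH(a)$.

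\begin{lem}\label{affine}
The reduced closure of $M^s_{0,c}$ in $M_{0,c}$ is isomorphic to $X_c$, with $M^s_{0,c}$ corresponding to $X_c^{sm}$. If $X_c$ is smooth, then $M_{0,c}=M^s_{0,c}$.
\end{lem}

\begin{proof}
The action of $Z_c$ on the line $E^G$ defines a morphism $M_{0,c}\to X_c$. The stable modules here are the simple ones. By (ii) they map bijectively to $X_c^{sm}$, and the inverse map is a morphism. So the closure is irreducible and birational to $X_c$.

On the closure, $Z_c$ acts on all of $E$ by scalars, since this is a closed condition. Every $h\in H_c$ is integral over $Z_c$, hence so is the function $\tr(h|E)$. These functions generate the coordinate ring \cite{LP}. Thus the closure is finite over $X_c$, and the map is an isomorphism because $X_c$ is normal.

If $X_c$ is smooth, all simple modules have dimension $|G|$. Then every module of that dimension is simple.
\end{proof}

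\subsection{Proof of Theorem~\ref{all}(a)}
Corollary~\ref{rot} and \eqref{KN} give a homeomorphism $M_\xi\to M_{0,\xi}$. It matches the stable loci, since the operators $a(v)$ and $a(v)^*$ span the same space before and after the rotation. Let $\ol M$ be the reduced closure of $M^s_\xi$. By Lemma~\ref{affine} we obtain a homeomorphism of pairs
\begin{equation}\label{pairs}
(\ol M,M^s_\xi)\cong(X_\xi,X_\xi^{sm}).
\end{equation}

Thus $M^s_\xi$ is connected and of pure complex dimension $2n$. By Lemma~\ref{harm}, its tangent space at any point is isomorphic to $\Ext^1_{H_\xi}(E',E')$, where $E'$ is the rotated module. This space has dimension $2n$. Hence the scheme $M^s_\xi$ is smooth and irreducible.

Consider the constant $\bG$-invariant alternating form on $\sR$ given by
$$\Omega(b,b')=\langle b,b'^\dagger\rangle=-\sum_i\tr\big(b(e_i)b'(Je_i)\big).$$
For $g\in\operatorname{Lie}\bG$ we have $\Omega([g,a],b)=-\tr(g\Lambda[a\wedge b])$, which vanishes if $[a\wedge b]=0$. So $\Omega$ descends to a closed 2-form on $M^s_\xi$. This form is nondegenerate, because $\sH(a)$ is stable under $\dagger$ and $\Omega(b,b^\dagger)=-\|b\|^2$.

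The free orbits in $V$ give simple $A$-modules, which form a nonempty open subset of $M^s_\xi$. Lemma~\ref{affine} with $c=0$ therefore gives a projective birational morphism $\ol M\to V/G$.

By \eqref{pairs} and normality of $X_\xi$, the complement of $M^s_\xi$ in $\ol M$ has codimension at least two. So the volume form $\Omega^n$ has neither zeros nor poles on the normalization $Y_\xi$. The ratio $\Omega^n/\omega^n$ is an invertible function on the union of the free orbits in $V$. The complement of that set has codimension at least two, so the ratio is constant. Hence $Y_\xi\to V/G$ is crepant.

Each point of the normal variety $X_\xi$ has arbitrarily small neighborhoods whose intersection with $X_\xi^{sm}$ is connected. By \eqref{pairs} the same holds for $(\ol M,M^s_\xi)$. So $\ol M$ is unibranch, and $Y_\xi\to\ol M$ is a homeomorphism. The last sentence of Theorem~\ref{all}(a) follows from \eqref{pairs} and the last claim of Lemma~\ref{affine}. \qed

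\begin{rem}
The scheme $M_\xi$ can have other components. Let $G=\{\pm1\}^2$ act on $\BC^4\oplus\BC^4$, so that $\fc=0$. Take two distinct nonzero orbits in the first summand. Their stabilizer has two characters; induce one from each orbit and take the direct sum. This constellation lies outside $\ol M$, since $\BC[V]^G$ does not act on it by scalars.
\end{rem}

\section{The proof of the main Theorem}

We compare a given resolution with $Y_\xi$ in codimension one, where the singularities of $V/G$ are Kleinian.

\subsection{Kleinian strata}
Call an open set $U\subset V/G$ \emph{large} if its complement has codimension at least three and $\operatorname{codim}V^{G_v}\le2$ for all $v\in V$ lying over $U$. If such a $v$ has stabilizer $H\ne1$, then $H\setminus\{1\}\subset S$, and $U$ is \'etale locally isomorphic to $(\BC^2/H)\times V^H$.

Let $\tU\to U$ be the closure of the set of free orbits in the $G$-Hilbert scheme, restricted over $U$. Locally it is the product of $V^H$ and the minimal resolution of $\BC^2/H$. The universal cluster $\CQ$ on $\tU$ is locally induced from the universal $H$-cluster $\bigoplus_\tau\tau\otimes\mathcal R_\tau$. The exceptional curves $C_{v,\sigma}$ over $v$ are indexed by the nontrivial $\sigma\in\Irr H$, and (see \cite{GV}, \cite{KV})
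\begin{equation}\label{gv}
\deg(\det\mathcal R_\tau|_{C_{v,\sigma}})=\delta_{\sigma\tau}.
\end{equation}
We write $Y_U$ for the preimage of $U$ in a variety $Y$ over $V/G$.

\begin{lem}\label{codim}
Let $Y$ be a crepant partial resolution of $V/G$.

a) For every large $U$, the complement of $Y_U$ in $Y$ has codimension at least two.

b) There is a large $U$ such that $\tU\to U$ factors through $Y_U$. If $Y$ is smooth, then $\tU=Y_U$.

c) A class in $\Pic(\tU)\otimes\BR$ which has degree zero on all the curves $C_{v,\sigma}$ is zero.
\end{lem}

\begin{proof}
a) By \cite{IR}, the crepant exceptional divisors over $V/G$ correspond to the conjugacy classes of elements $g$ of age one, and the center of such a divisor is the image of $V^g$. In $Sp(V)$ the age of $g$ is $\frac12\operatorname{codim}V^g$. So all these centers have codimension two and meet $U$.

b) The morphism $Y\to V/G$ is an isomorphism over the smooth locus. At the generic point of a stratum of codimension two, it is a crepant partial resolution of a Du Val singularity, and so it is dominated by the minimal resolution. Hence the indeterminacy locus of $\tU\dashrightarrow Y$ has closed image of codimension at least three in $U$. Remove this image. Finally, a proper crepant birational morphism of smooth varieties is an isomorphism.

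c) The class group of $V/G$ is finite, so the class is represented by a combination of exceptional divisors. Restrict to transversal surfaces. There the intersection form on the exceptional curves is negative definite, so all coefficients vanish.
\end{proof}

\begin{lem}\label{recog}
Let $Y$ and $U$ be as in Lemma~\ref{codim}(b), and let $\xi$ be rational. Let $\CQ'$ be a family of $\xi$-semistable constellations on $\tU$, on which $\BC[V]^G$ acts through $\tU\to U$. Suppose that $L_\xi(\CQ')$ has the same degrees on all the curves $C_{v,\sigma}$ as some ample $\BQ$-line bundle $L$ on $Y$. Then there is an isomorphism $Y\cong Y_\xi$ over $V/G$ compatible with the classifying morphism of $\CQ'$.
\end{lem}

\begin{proof}
The generic member of $\CQ'$ is a free orbit. So the classifying morphism lands in $\ol M$, and it lifts to a proper birational morphism $\tU\to(Y_\xi)_U$. By Lemma~\ref{codim}(c), the polarization of $Y_\xi$ and the bundle $L$ have proportional pull-backs to $\tU$.

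Both $Y$ and $Y_\xi$ are normal crepant partial resolutions. By Lemma~\ref{codim}(a), the sections of a line bundle on either of them are the same as the sections of its pull-back to $\tU$. So both varieties equal $\Proj\bigoplus_kH^0(\tU,L^{km})$ for sufficiently divisible $m$.
\end{proof}

\subsection{Proof of Theorem~\ref{all}(b)}
Let $Y$ be a crepant partial resolution with an ample line bundle $L$, and let $U$ be as in Lemma~\ref{codim}(b). For $v$ over $U$ with stabilizer $H\neq1$, let $d(H,\sigma)\ge0$ be the degree of $L$ on $C_{v,\sigma}$. This does not depend on $v$, since such $v$ form a connected open subset of $V^H$. It is also invariant under conjugation by $G$.

Each $s\in S$ lies in exactly one such $H$, the pointwise stabilizer of $V^s$. A class function on $H$ which vanishes at $1$ can have arbitrary pairings with the nontrivial characters, and it is determined by them. So there is a unique $\xi\in\fc$ with
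$$\theta_\xi(\Ind_H^G\sigma)=[G:H]\sum_{s\in H\setminus\{1\}}\xi_s\tr(s|\sigma)=d(H,\sigma)$$
for all $H$ and all nontrivial $\sigma\in\Irr H$. This $\xi$ is rational.

A proper submodule of a fiber of $\CQ$ is induced from a proper submodule of an $H$-cluster, and the latter has no $H$-invariants. Hence the fibers of $\CQ$ are $\xi$-semistable. By \eqref{gv}, the degree of $L_\xi(\CQ)$ on $C_{v,\sigma}$ is
$$\sum_\rho\theta_\xi(\rho)\,[\rho|_H:\sigma]=\theta_\xi(\Ind_H^G\sigma)=d(H,\sigma).$$
Now apply Lemma~\ref{recog}. \qed

\subsection{The Procesi bundle in codimension one}
Let $Y$ and $\CP$ be as in Theorem~\ref{main}. Choose a large $U$ with $Y_U=\tU$. Let $\theta$ be a real additive function on $G$-modules with $\theta(\BC G)=0$. If $\CF$ is a sheaf with proper support of dimension at most one, then by Riemann--Roch
\begin{equation}\label{rr}
\theta(\Phi\CF)=\sum_\rho\theta(\rho)\chi(\CP_\rho\otimes\CF)=L_\theta(\CP)\cdot[\CF],
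\end{equation}
where $[\CF]$ is the 1-cycle of $\CF$. The next argument is in the spirit of \cite{BM} and \cite{CI}.

\begin{lem}\label{curve}
If $L_\theta(\CP)$ is ample and $p\in Y_U$, then $\theta(N)>0$ for every proper nonzero submodule $N\subset\CP_p$.
\end{lem}

\begin{proof}
Put $\CF=\Phi^{-1}(N)$. The functor $\Phi$ is linear over $\BC[V]^G$. So $\CF$ is supported on the fiber of $\pi$ through $p$, which has dimension at most one.

For any $p'\in Y$ we have $\Phi(\CO_{p'})=\CP_{p'}$, and by Serre duality
$$\Ext^i(\CF,\CO_{p'})=\Ext^i_A(N,\CP_{p'})=\Ext_A^{2n-i}(\CP_{p'},N)^*.$$
The space $\Hom_A(\CP_{p'},\CP_p)=\Hom(\CO_{p'},\CO_p)$ is zero or consists of scalars. Therefore $\Hom_A(\CP_{p'},N)=0$, and the groups above vanish unless $0\le i\le2n-1$. Thus $\CF$ is locally a complex of vector bundles in degrees $-(2n-1),\dots,0$.

The derived dual $\CF^\vee$ has cohomology in degrees $\le2n-1$, supported in codimension $\ge2n-1$. Hence $\CF=\CF^{\vee\vee}$ has no cohomology in negative degrees. So $\CF$ is a nonzero sheaf of projective dimension at most $2n-1$, and its support has dimension exactly one. By \eqref{rr} we get $\theta(N)>0$.
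\end{proof}

\begin{lem}\label{cone}
The cone $\fc(\CP)$ is open and nonempty, and the rational points are dense in it.
\end{lem}

\begin{proof}
Openness is clear. Write $\theta(N)=\tr(z|N)$, where $z=\sum z_gg$ is central and $z_1=0$. Let $\xi$ be the restriction of $g\mapsto z_g$ to $S$. It is real. If $\theta$ is rational, then so is $\xi$, because $S$ is stable under $g\mapsto g^k$ for $k$ prime to $|G|$. This gives the density of rational points.

The algebra $A$ is graded and of finite global dimension, so $K_0(A)$ is generated by the summands of $A$. Hence the bundles $\CP^\vee_\rho$ generate $K_0(Y)$, and the $\det\CP_\rho$ generate $\Pic Y$. As $\CP^G=\CO_Y$, we can choose $\theta$ with $\theta(\BC G)=0$ and $L_\theta(\CP)$ ample.

The cohomology modules of $\Phi(\CO_{C_{v,\sigma}})$ are induced from $G_v$, so their characters vanish outside $S\cup\{1\}$. By \eqref{rr}, the classes $L_\theta(\CP)$ and $L_\xi(\CP)$ have the same degrees on all the curves $C_{v,\sigma}$. They are equal by Lemma~\ref{codim}(a),(c). Thus $\xi\in\fc(\CP)$.
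\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{proofmain}
Let $\xi\in\fc(\CP)$ be rational. By Lemma~\ref{curve}, the restriction $\CP|_{Y_U}$ is a family of $\xi$-stable constellations. By Lemma~\ref{recog}, its classifying morphism extends to an isomorphism $Y\cong Y_\xi$.

Suppose first that $X_\xi$ is smooth. Then $Y_\xi=M_\xi=M^s_\xi$ by Theorem~\ref{all}(a). The universal family, normalized to have trivial invariants, agrees with $\CP$ on $Y_U$. Both are vector bundles and $Y\setminus Y_U$ has codimension at least two, so they agree on $Y$, together with the actions of $A$. This proves the theorem for such $\xi$.

It remains to see that $X_\xi$ is always smooth. Since $V/G$ has a symplectic resolution, $X_c$ is smooth for all $c$ in a dense Zariski open subset of $\fc$, by Ginzburg and Kaledin \cite[Corollary 1.21]{GK}. So the parameters already treated are dense in $\fc(\CP)$.

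Let $N$ be a proper nonzero submodule of any fiber of $\CP$. The linear function $\xi\mapsto\theta_\xi(N)$ is positive on a dense subset of the open cone $\fc(\CP)$, hence on all of it. Thus for every rational $\xi\in\fc(\CP)$ the family $\CP$ defines a morphism $Y\to M^s_\xi$. It agrees with the surjection $Y\cong Y_\xi\to\ol M$ on $Y_U$, hence everywhere. Therefore $M^s_\xi$ is closed in $M_\xi$, and $X_\xi$ is smooth by Theorem~\ref{all}(a). \qed

\section{Supports and generators}\label{secsupp}

\subsection{Proof of Theorem~\ref{support}}
Fix a rational $\xi\in\fc(\CP)$. Then $Y=M_\xi$, and $X_\xi$ is smooth. Take the basis $x_i$ orthonormal for a $G$-invariant metric, and put $Jx_i=y_i$. Then the circle $S^1\subset T$ commutes with $J$, and hence with the rotation.

\medskip
\emph{Fixed points.} Let $a\in\sM(\xi,0)$ represent a fixed point $p$. For each $t\in S^1$ there is a unique element of $\bK$ which is trivial on $E^G$ and conjugates $a$ to $t\cdot a$. These elements define a grading of $E$ compatible with both $a$ and $a+a^\dagger$. The same argument applies in the other direction. So the fixed points correspond to the simple $H_\xi$-modules $E'$ that admit a grading, and $\CP_p\cong E'$ as graded $G$-modules.

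By \cite[\S4]{G1}, these modules are the heads $E'_\sigma$ of the baby Verma modules, for $\sigma\in\Irr G$. The lowest degree component of $E'_\sigma$ is $\sigma$, and $E'_\sigma/\sum x_iE'_\sigma=\sigma$. This proves (a).

The torus preserves $\Omega$ and has isolated fixed points, so the cells are affine spaces of dimension $n$. Their union $\fL$ is the locus where the $G$-invariants of positive degree in $\BC[x_1,\dots,x_n]$ vanish.

Let $w(p)$ be the weight at $p$ of an equivariant ample line bundle. An equivariant projective embedding shows that, with a suitable choice of sign,
\begin{equation}\label{weight}
w(p')<w(p)\quad\text{for all fixed points }p'\in\fL_p\setminus\{p\}.
\end{equation}
The opposite inequality holds for the cells defined by $t\to0$. In particular, $\preceq$ is a partial order.

\medskip
\emph{The Koszul complex.} The quotient $\CP/\sum x_i\CP$ is supported on $\fL$, which has dimension $n$. As $\CP$ is Cohen--Macaulay of dimension $2n$, the $x_i$ form a regular sequence on it. So $\CF_\rho$ is resolved by the complex $\Hom_G(\rho,\Lambda^\bullet\fh^*\otimes\CP)$, and it is Cohen--Macaulay of dimension $n$. It is nonzero at $p_\rho$ by (a). Its cycle is therefore a nonzero effective combination $\sum m_p[\fL_p]$.

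The class of the derived fiber of $\CF_\rho$ at $p_\sigma$ in $K^T(pt)$ depends only on the graded $G$-module $\CP_{p_\sigma}$. So it equals the graded Euler characteristic of the Koszul complex $\Hom_G(\rho,\Lambda^\bullet\fh^*\otimes E'_\sigma)$. The homology of this complex is
$$\Tor^{H_\xi}_\bullet(\Delta_\rho,E'_\sigma),\qquad\text{where }\Delta_\rho=\rho^*\otimes_{\BC[x]\rtimes G}H_\xi .$$

Let $\sigma\ne\rho$. Then $\Tor_0=\Hom_G(\rho,\sigma)=0$. Let $\mathfrak m\subset Z_\xi$ be the annihilator of $E'_\sigma$. By fact (ii) we have $H_\xi/\mathfrak mH_\xi=\End E'_\sigma$, so $\Delta_\rho=\Delta_\rho\mathfrak m$. By Nakayama's lemma $\Delta_\rho$ vanishes near $\mathfrak m$, and all the groups $\Tor$ vanish. The class of the cycle of $\CF_\rho$ is the leading term of its equivariant Chern character. Hence this class restricts to zero at $p_\sigma$.

\medskip
\emph{Triangularity and uniqueness.} Consider any nonzero combination $\sum n_p[\fL_p]$, and let $p$ be maximal among the points with $n_p\ne0$. No other component of the cycle passes through $p$, and $\fL_p$ is smooth at $p$. So the restriction of the class to $p$ is $n_p$ times the product of the normal weights, which is nonzero.

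Applied to the cycle of $\CF_\rho$, this shows that $p_\rho$ is the only maximal point with nonzero coefficient. Applied to the difference of two cycles as in (b), it gives uniqueness.

\medskip
\emph{The leading coefficient.} It remains to show that $m=m_{p_\rho}$ equals $1$. Let $\rho'$ be the highest degree component of $\CP_{p_\rho}$, and put $\CF'=\Hom_G(\rho',\CP/\sum y_i\CP)$. Exchange the roles of $\fh$ and $\fh^*$ in the preceding steps. We find that the cycle of $\CF'$ consists of the opposite cell of $p_\rho$, with some multiplicity $m'>0$, and opposite cells of points with larger $w$.

The supports of $\CF_\rho$ and $\CF'$ meet in a closed $T$-stable subset of the projective variety $\pi^{-1}(0)$. By \eqref{weight} its only fixed point is $p_\rho$, so it consists of $p_\rho$ alone. Near this point the two supports are smooth and transversal. Hence $\chi(\CF_\rho,\CF')=\pm mm'$.

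On the other hand, the functor $-\otimes^L_A\CP$ is fully faithful, since $R\!\Hom(\CP,\CP)=A$. It takes the right modules $\rho^*\otimes\BC[V]/(x)$ and $\rho'^*\otimes\BC[V]/(y)$ to $\CF_\rho$ and $\CF'$. The space $\Ext^\bullet_{\BC[V]}(\BC[V]/(x),\BC[V]/(y))$ is one-dimensional. So $\Ext^\bullet(\CF_\rho,\CF')$ has dimension at most one, and $m=m'=1$. \qed

\subsection{Generators of the fibers}
The equation $D(a)=\kappa_\xi$ also restricts the representations that can generate a fiber.

\begin{prop}\label{top}
In the setting of Theorem~\ref{main}, let $\xi\in\fc(\CP)$ be rational, and let $\sigma\in\Irr G$ occur in $\CP_p/V\CP_p$ for some $p\in Y$. Then for every $u\in V$ the operator $\sum_{s\in S}\xi_s\|u_s\|^2s$ is negative semidefinite on $\sigma$.
\end{prop}

\begin{proof}
Represent $p$ by $a\in\sM(\xi,0)$. Corollary~\ref{rot}(a), evaluated on $(u,Ju)$, gives
$$[a(u),a(u)^*]+[a(Ju),a(Ju)^*]=\sum_{s\in S}\xi_s\|u_s\|^2s .$$
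The orthogonal complement of $V\CP_p$ contains $\sigma$ and is killed by all the $a(v)^*$. For $f$ in this complement, the quadratic form of the left hand side is $-\|a(u)f\|^2-\|a(Ju)f\|^2\le0$.
\end{proof}

For symmetric groups this gives the property singled out in the footnote of \cite{BF}, by a computation with contents as in \cite{Gr}. Let $G=\fS_n$ with $n\ge2$. The space $\fc$ is a line, and after replacing $\CP$ by its dual if necessary we may take $\xi=-1$.

Suppose that the representation indexed by a partition $\lambda$ occurs in $\CP_p/V\CP_p$. Put $k=\lambda_1$ and $u=x_1+\dots+x_k$. The proposition says that $\sum_{i\le k<j}(ij)$ is positive semidefinite on this representation. Its restriction to $\fS_k\times\fS_{n-k}$ contains $(k)\boxtimes(\lambda_2,\lambda_3,\dots)$. The sum of all transpositions acts on an irreducible representation by the sum of the contents, so on this constituent our operator acts by $-(n-k)$. Hence $\lambda=(n)$.

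By Nakayama's lemma, the fibers over $\pi^{-1}(0)$ are therefore generated by their invariants. The locus where generation fails is closed and stable under dilations, so it is empty. This is the $n!$ theorem of \cite{H1}.

\end{document}
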